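\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cR{\mathcal R}\def\cP{\mathcal P}\def\fa{\mathfrak a}\def\sll{\mathfrak{sl}}
\def\Sel{\operatorname{Sel}}\def\Vol{\operatorname{Vol}}\def\tr{\operatorname{tr}}
\def\covol{\operatorname{covol}}\def\dist{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The average sizes of the 2- and 3-Selmer groups\\ of elliptic curves ordered by the coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Order the elliptic curves $y^2=x^3+Ax+B$ over $\Q$ by $\max(|A|,|B|)$. Janbazi showed that the $2$-Selmer group then has average size at most $3$, so that the average rank is at most $3/2$. We prove that the average size of the $2$-Selmer group is exactly $3$, and that of the $3$-Selmer group is exactly $4$. Consequently the average rank is at most $13/12$, and at least one eighth of the curves have rank $0$. The main new ingredients are a count of ternary cubic forms very close to the cone $J=0$, and a geometric sieve that works in such thin regions.
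\end{abstract}

\section{Introduction}
Each elliptic curve over $\Q$ has exactly one model $E_{A,B}:y^2=x^3+Ax+B$ with $A,B\in\Z$ for which no prime satisfies both $p^4\mid A$ and $p^6\mid B$. Poonen and Rains \cite{PR} predict that the $p$-Selmer group has average size $p+1$. For the naive height $\max\{4|A|^3,27B^2\}$ and $p=2,3,5$, this is a theorem of Bhargava and Shankar \cite{BS2,BS3,BS5}.

Our subject is the coefficient height
\[
h(E_{A,B}):=\max\{|A|,|B|\}.
\]
The curves with $h<X$ have naive height up to about $X^3$, and they make up a proportion of only about $X^{-1/2}$ of the curves of that naive height. The theorems of Bhargava and Shankar therefore do not apply to them. Janbazi \cite{Ja} proved that in this ordering the $2$-Selmer group has average size at most $3$, whence the average rank is at most $3/2$, and expected the Selmer bound to be an equality. We prove that it is, and we also carry out the $3$-descent.

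\begin{theorem}\label{main}
In the ordering of elliptic curves over $\Q$ by $h$, the $2$-Selmer group has average size $3$ and the $3$-Selmer group has average size $4$.
\end{theorem}

The same averages hold in every large family (Theorem \ref{large}). With an argument on root numbers, this gives:

\begin{cor}\label{rank}
In the ordering by $h$, the limit superior of the average rank is at most $13/12$, and the curves of rank $0$ have lower density at least $1/8$.
\end{cor}

Elements of these Selmer groups are represented by integral binary quartic and ternary cubic forms. Both kinds of form have two basic invariants $I,J$, which we normalize as in \cite{BS2,BS3}. Call a form of nonzero discriminant \emph{nontrivial} if it has no rational root (for quartics) or no rational flex (for cubics). Quartic forms with $|I|,|J|<X$ were counted in \cite{Ja}. For cubic forms we prove the following.

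\begin{theorem}\label{cubics}
There are $\frac{16}{9}\zeta(2)\zeta(3)X^2+o(X^2)$ classes under $\mathrm{SL}_3(\Z)$ of nontrivial integral ternary cubic forms with $|I|,|J|<X$.
\end{theorem}

Such counts give upper bounds for Selmer averages. Equality needs a tail estimate, which for quartic forms is the problem left open in \cite[\S4.3]{Ja}.

\begin{theorem}\label{tail}
Let $M\ge3$. The number of classes of nontrivial integral binary quartic forms, or ternary cubic forms, with $|I|,|J|<X$ and with discriminant divisible by $p^2$ for some prime $p>M$, is $O(X^2/M)+o(X^2)$.
\end{theorem}

For comparison, the uniformity estimate of Shankar and Taniguchi \cite{ST} for quartic forms of naive height at most $X^3$ has an error term $X^{11/5+\epsilon}$, which exceeds the size of our family. Our method does not reach the $4$- and $5$-Selmer groups, and we do not obtain for $h$ the rank bound $0.885$ of \cite{BS5}.

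\subsection{Methods of proofs}
The forms to be counted have coefficients of some size $\lambda$ and lie near the cone $J=0$. Quartic forms lie within $O(1)$ of it. Cubic forms lie within $O(1/\lambda)$, and here curvature alone cannot suffice: near a rational quadric cone, lattice points fail to equidistribute at exactly this distance. We compute the third-order term of the cone $J=0$. It turns out to be the cubic form $\tr Y^3$ on traceless $3\times3$ matrices, which is nondegenerate enough for van der Corput's method. To treat the cusp we note that the cone is projectively self-dual, and we adapt to orbits the bootstrapping argument of Huang \cite{Hu}.

The geometric sieve of Ekedahl \cite{Ek} and Bhargava \cite{Bh2} has an error term at least as large as our main term. We replace it by a construction of auxiliary polynomials, which confines the points to be sifted in a short box to a few varieties of bounded degree. For cubic forms we use boxes tangent to the cone, as in \cite{El,BY}, and count points on those varieties by a theorem of Salberger \cite{Sa}. Quartic forms with one double root modulo $p$ need a separate argument. It uses Poisson summation for moderate $p$. For large $p$ it uses the link with quartic rings \cite{Wo}, which is also exploited in \cite{BS2,ST}.

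Section \ref{s2} sets up the count and cuts off the cusp. Section \ref{s3} proves equidistribution and Theorem \ref{cubics}, and Section \ref{s4} proves Theorem \ref{tail}. The applications to elliptic curves are in Section \ref{s5}.

\section{Counting classes of integral forms near a cone}\label{s2}
Let $n\in\{2,3\}$, $k=n-1$ and $d=5k$. Let $V$ be the $d$-dimensional space of binary quartic forms if $n=2$, and of ternary cubic forms if $n=3$. The group $G=\mathrm{PGL}_n$ acts by $(gv)(x)=v(xg)/\det(g)^{4-n}$. A \emph{class} is an orbit of $\Gamma=G(\Z)$ on $V_\Z$. A form is \emph{generic} if it is nontrivial and has trivial stabilizer in $G(\Q)$. We use the invariants
\[
(A,B)=(-I/48,\,-J/1728)\quad(n=2),\qquad (A,B)=(-I/3,\,-J/27)\quad(n=3),
\]
which have degrees $2k$ and $3k$ and coefficients in $\Z[1/6]$. Put $\Delta=-4A^3-27B^2$ and
\[
\cC=\{v\in V_\R:B=0,\ A\ne0\}\ \subset\ \cU=\{v\in V_\R:27B^2<4|A|^3\}.
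\]
We regard forms as symmetric tensors and use the standard inner product on tensors. Then $\langle gv,g^{-t}\xi\rangle=\langle v,\xi\rangle$, and the dual lattice $V_\Z^*$ is contained in $V_\Z$. Volume is normalized so that $V_\Z$ has covolume $1$. We write $e(x)=e^{2\pi\sqrt{-1}x}$, and $\epsilon$ denotes a sufficiently small positive constant.

\subsection{Smooth averaging}
Fix nonnegative functions $\psi\in C_c^\infty(\cU)$ and $\omega\in C_c^\infty(\R)$, on which implied constants may depend. For $1\le T\le\lambda^k$ put
\[
\Phi(v)=\Phi_{\lambda,T}(v):=\psi(v/\lambda)\,\omega\big(TB(v/\lambda)\big),\qquad\text{so that}\quad\int\Phi\ll\lambda^d/T.
\]
The height $h$ corresponds to the extreme case
\begin{equation}\label{crit}
X=\lambda^{2k},\qquad T=\lambda^k,\qquad TB(v/\lambda)=B(v)/X,\qquad \lambda^d/T=X^2.
\end{equation}
In upper bounds we may always decrease $T$, after enlarging $\omega$.

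Let $\cF$ be a fundamental domain for $G(\R)/\Gamma$ inside a Siegel set. For any $\Gamma$-invariant bounded weight $w$, unfolding gives
\begin{equation}\label{unfold}
\int_\cF\sum_{v\in V_\Z}w(v)\Phi(gv)\,dg=\sum_{v\in\Gamma\backslash V_\Z}\frac{w(v)}{\#\Gamma_v}\int_{G(\R)}\Phi(gv)\,dg .
\end{equation}
The action of $G(\R)$ on $\cU$ is proper, with stabilizers of bounded order. Hence every nonnegative smooth invariant function on $\cU$, with compact support modulo $G(\R)$, has the form $\int\psi(gv)\,dg$.

Let $\|g\|$ be the ratio of the extreme singular values of $g$. The part of $\cF$ where $\|g\|>K$ has measure $O(1/K)$. For a lattice $L\subset V_\R$ put $\Pi(L)=\sum_{\zeta\in L^*}(1+\lambda|\zeta|)^{-d-1}$. If $b_1,\dots,b_d\in L$ are linearly independent, then $\zeta$ is determined by the integers $\langle\zeta,b_i\rangle$, and so
\begin{equation}\label{Pi}
\Pi(L)\ll\prod_i(1+|b_i|/\lambda).
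\end{equation}

\begin{lemma}\label{siegel}
Let $\cF_\lambda$ be the set of $g\in\cF$ such that $\psi(gv/\lambda)\neq0$ for some $v\in V_\Z$. Let $\cF'_\lambda$ be the subset for which $v$ can be taken nontrivial. For $0<\eta<1$,
\[
\int_{\cF_\lambda}\Pi(gV_\Z)\,dg\ll1,\qquad \int_{g\in\cF'_\lambda,\ \|g\|>\lambda^\eta}\Pi(gV_\Z)\,dg\ll\lambda^{-\eta}.
\]
\end{lemma}
\begin{proof}
We follow \cite{BS2,BS3}. Up to a bounded factor on the left, $g$ is diagonal. If $n=2$, it scales the monomials by $s^2,s,1,s^{-1},s^{-2}$, where $s\asymp\|g\|$, and the measure is $s^{-1}d^\times s$. Since $\Delta(v)\ne0$ we have $s\ll\lambda$, and if $v$ is nontrivial then $s^2\ll\lambda$. Both claims follow from $\Pi\ll1+s^2/\lambda$.

If $n=3$, the monomials $x^3,x^2y,xy^2,x^2z,y^3$ are scaled by $s^2t,st,t,s,t/s$, and the others by $O(1)$. Here $s,t\gg1$, $st\asymp\|g\|$, and the measure is $(st)^{-2}d^\times s\,d^\times t$. We have $s\ll\lambda$ because $v$ is not singular at $(1:0:0)$, and $t\ll\lambda s$ because $z\nmid v$. If $v$ is nontrivial, then $(1:0:0)$ is not a flex, so $t\ll\lambda$. By \eqref{Pi},
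\[
(st)^{-2}\,\Pi\ll\frac1{(st)^2}+\frac1{\lambda t}+\frac s{\lambda^2}+\frac{st}{\lambda^3},
\]
and integration gives both claims.
\end{proof}

\subsection{The geometry of the cone}\label{geom}
\begin{lemma}\label{cone}
The second fundamental form of $\cC$ has constant rank $r$, as follows.
\begin{itemize}
\item[\rm(a)] If $n=2$, then $r=2$ and $\cC$ is ruled by $2$-dimensional subspaces along which the normal is constant. Every nonzero normal vector has $A\neq0$ and $B\ne0$.
\item[\rm(b)] If $n=3$, then $r=8$. If $\xi\ne0$ is normal to $\cC$ at $v$, then $\xi\in\cC$ and $v$ is normal to $\cC$ at $\xi$.
\end{itemize}
\end{lemma}
\begin{proof}
All points of $\cC$ are equivalent under $G(\C)\times\C^\times$, so it suffices to work over $\C$ at one point.

(a) For $v=\sum a_ix^{4-i}y^i$ we have
\begin{equation}\label{J}
J=72a_0a_2a_4+9a_1a_2a_3-27a_0a_3^2-27a_1^2a_4-2a_2^3.
\end{equation}
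Near $x^4+y^4$ the cone is $a_2=\frac38(a_1^2/a_0+a_3^2/a_4)$, up to terms of higher order in $a_1,a_3$. Along the plane $a_1=a_2=a_3=0$ the normal is $x^2y^2$, for which $I=1$ and $J=-2$.

(b) Let $m=(\sqrt3-1)/2$ and $m'=(-\sqrt3-1)/2$, so that $m+m'=-1$ and $mm'=-1/2$. The Hesse cubic $v_*=x^3+y^3+z^3+6mxyz$ lies on $\cC$, since its invariants are nonzero multiples of $m-m^4\ne0$ and $1-20m^3-8m^6=0$. As a tensor,
\[
v_*=\sum_{i,j\in\F_3}\mu(j)\,e_i\otimes e_{i+j}\otimes e_{i+2j},\qquad \mu(0)=1,\quad\mu(\pm1)=m.
\]
Define $\xi_*\in\cC$ and $\mu'$ in the same way from $m'$. For $3\times3$ matrices $M_i$, consider the symmetric trilinear form
\[
\Theta(M_1,M_2,M_3)=\langle\xi_*,(M_1\otimes M_2\otimes M_3)v_*\rangle .
\]
Let $\rho=e(1/3)$. For $\chi=(a,b)\in\F_3^2$ put $W_\chi e_i=\rho^{b(i-a)}e_{i+a}$. Then $W_\chi W_{\chi'}=\rho^{ab'-a'b}W_{\chi+\chi'}$, and the $W_\chi$ with $\chi\ne0$ form a basis of $\sll_3$. The value $\Theta(W_{\chi_1},W_{\chi_2},W_{\chi_3})$ vanishes unless $\chi_1+\chi_2+\chi_3=0$. In that case, writing $\chi_2-\chi_1=(a,b)$, we find
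\begin{equation}\label{Theta}
\Theta(W_{\chi_1},W_{\chi_2},W_{\chi_3})=3\rho^{ab}\sum_{j\in\F_3}\mu(j)\mu'(j+a)\rho^{-bj}=\tfrac92\kappa(a,b),
\end{equation}
where $\kappa$ is the even function with
\[
\kappa(0,0)=0,\qquad\kappa(0,1)=1,\qquad\kappa(1,0)=-1,\qquad\kappa(1,\pm1)=\mp\sqrt{-1}.
\]
In particular $\Theta(M,1,1)=0$ for all $M$. So $\xi_*$ is normal to the tangent space $\mathfrak{gl}_3v_*$, and symmetrically $v_*$ is normal at $\xi_*$.

Let $U=\sum_{\chi\ne0}u_\chi W_\chi\in\sll_3$ act on $V$ as a derivation $D_U$, and put $Q_j(U)=\langle\xi_*,D_U^jv_*\rangle$. The second fundamental form on $\sll_3v_*$ is
\begin{equation}\label{Q2}
Q_2(U)=6\Theta(U,U,1)=27\sum_{\chi\neq0}\kappa(\chi)u_\chi u_{-\chi},
\end{equation}
which has rank $8$.
\end{proof}

\subsection{Bounds on the Fourier transform}
Fix a compact neighbourhood of $\operatorname{supp}\psi$ in $\cU$. Let $\cC^*$ be the closed cone of vectors normal to $\cC$ at points of this neighbourhood, together with $0$.

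\begin{lemma}\label{fourier}
For every $\nu>0$,
\[
\widehat\Phi(\zeta)\ll_\nu\frac{\lambda^d}{T}\,(1+\lambda|\zeta|)^{-r/2}\,(1+\lambda|\zeta|/T)^{-\nu}\,\big(1+\lambda\dist(\zeta,\cC^*)\big)^{-\nu}.
\]
\end{lemma}
\begin{proof}
By scaling we take $\lambda=1$, with $T\ge1$ arbitrary. The claim is clear if $T$ or $\zeta$ is bounded, so we may assume that $\psi$ is supported near one point of $\cC$. By Lemma \ref{cone} there are local coordinates
\[
v=\sum_{i=1}^{d-1-r}t_i\,\mathbf e_i(u)+\frac yT\,\mathbf n,\qquad u\in\R^r,
\]
where the $\mathbf e_i(u)$ span a ruling and $\mathbf n$ is a fixed transversal vector. In these coordinates $T\Phi\,dv$ has a density that is bounded in $C_c^\infty$, uniformly in $T$.

If the direction of $\zeta$ is not close to the normal, integration by parts gives rapid decay. Otherwise $|\langle\zeta,\mathbf n\rangle|\asymp|\zeta|$, and the $y$-integral gives the factor $(1+|\zeta|/T)^{-\nu}$. The phase has one nondegenerate critical point $u(t,\zeta)$ in $u$. Stationary phase gives $|\zeta|^{-r/2}e(-\mathcal H(t,\zeta))$ times an amplitude with bounded $t$-derivatives, where $\mathcal H$ is the critical value.

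Let $D$ be the distance from $\zeta$ to the normals of our chart, so $D\geq\dist(\zeta,\cC^*)$. The function $\mathcal H$ is smooth and homogeneous of degree one in $\zeta$, and it vanishes for all $t$ when $\zeta$ is such a normal. Hence all its $t$-derivatives are $O(D)$. On the other hand $\partial\mathcal H/\partial t_i=\langle\zeta,\mathbf e_i(u(t,\zeta))\rangle$, and $\zeta$ is orthogonal to the remaining tangent directions at the critical point. Hence $|\nabla_t\mathcal H|\gg D$. Integration by parts in $t$ gives the last factor.
\end{proof}

Fix a small constant $c_0>0$. Call $\zeta$ \emph{resonant} if
\[
0<|\zeta|\le T\lambda^{\epsilon-1}\qquad\text{and}\qquad\dist(\zeta,\cC^*)\le\min(c_0|\zeta|,\lambda^{\epsilon-1}).
\]
By Lemma \ref{cone}, a resonant $\zeta$ satisfies
\begin{equation}\label{res}
|A(\zeta)|\asymp|\zeta|^{2k},\qquad |B(\zeta)|\asymp|\zeta|^3\quad(n=2),\qquad B(\zeta)\ll|\zeta|^5\lambda^{\epsilon-1}\quad(n=3),
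\end{equation}
and for $n=3$ its direction lies in a compact subset of $\cU$. For all other $\zeta$, Lemma \ref{fourier} gives $\widehat\Phi(\zeta)\ll\lambda^dT^{-1}(1+\lambda|\zeta|)^{-d-1}$. Let $\cR(L)$ be the sum of $(\lambda|\zeta|)^{-r/2}$ over the resonant $\zeta\in L^*$. Poisson summation yields
\begin{equation}\label{poisson}
\covol(L)\sum_{v\in v_0+L}\Phi(v)=\int\Phi+O\Big(\frac{\lambda^d}T\big(\Pi(L)-1+\cR(L)\big)\Big).
\end{equation}

\subsection{Cutting off the cusp}
\begin{proposition}\label{cusp}
For $0<\eta<1$ and $1\le T\le\lambda^k$,
\[
\int_{g\in\cF,\ \|g\|>\lambda^\eta}\ \sum_{v\ \mathrm{nontrivial}}\Phi(gv)\,dg\ll\lambda^{d-\eta/2}/T.
\]
\end{proposition}
\begin{proof}
We claim that
\begin{equation}\label{Rbound}
\int_\cF\cR(gV_\Z)\,dg\ll\lambda^{-3\sigma}\qquad\text{if }T\le\lambda^{k-\sigma}\text{ and }0<\sigma<1.
\end{equation}
Granting this, replace $T$ by $\min(T,\lambda^{k-\eta/2})$, which costs a factor of at most $\lambda^{\eta/2}$. Then \eqref{poisson} and Lemma \ref{siegel} give the proposition.

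Let $\xi\in V_\Z^*$, and suppose that $\zeta=g^{-t}\xi$ is resonant. Since $A(\zeta)=A(\xi)$ has bounded denominator, \eqref{res} gives $|\zeta|\gg1$. For $n=2$ this contradicts $|\zeta|\le\lambda^{\epsilon-\sigma}$, and \eqref{Rbound} follows.

Let $n=3$. Write $\mathcal N_c(\mu)$ for the number of classes, trivial ones included, with $\Delta\ne0$, $\mu^4/c\le|A|\le c\mu^4$ and $|B|\le c\mu^4$. It grows at most polynomially in $\mu$, by \eqref{unfold} and the bounds on $s,t$ in Lemma \ref{siegel}. Let $\beta$ be the infimum of the $\beta'\ge0$ such that $\mathcal N_c(\mu)\ll_c\mu^{8+\beta'}$ for every $c$.

If $|\zeta|\asymp\mu$, then $\mu\ll\lambda^{1-\sigma+\epsilon}$, and \eqref{res} gives $|A(\xi)|\asymp\mu^4$ and $B(\xi)\ll\mu^4$. For a given $\xi$, the relevant $g\in G(\R)$ have measure $O(1)$, by properness. Unfolding and summing over dyadic $\mu$, we obtain
\begin{equation}\label{boot}
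\int_\cF\cR(gV_\Z)\,dg\ll\sum_\mu(\lambda\mu)^{-4}\mathcal N_{O(1)}(\mu)\ll\lambda^{(1-\sigma)(4+\beta)-4+O(\epsilon)}.
\end{equation}
Suppose that $\beta>0$, and take $\sigma=\beta/(4+\beta)$ and $T=\lambda^{2-\sigma}$. Then \eqref{unfold}, \eqref{poisson}, \eqref{boot} and Lemma \ref{siegel} give $\mathcal N_c(\lambda)\ll\lambda^{8+\sigma+O(\epsilon)}$. This is impossible because $\sigma<\beta$. So $\beta=0$, and \eqref{boot} implies \eqref{Rbound}.
\end{proof}

\section{Equidistribution of integral forms of bounded height}\label{s3}
\begin{theorem}\label{equi}
For $1\le T\le\lambda^k$, $g\in G(\R)$, $q\ge1$ and $v_0\in V_\Z$,
\[
\sum_{v\in v_0+qV_\Z}\Phi(gv)=q^{-d}\int\Phi+O\big((q\|g\|)^{O(1)}\lambda^{d-1/25}/T\big).
\]
\end{theorem}

\subsection{The cone of ternary cubics to third order}
\begin{lemma}\label{rank6}
Let $n=3$ and $v_*\in\cC$. There are real linear coordinates in which $\cC$ is, near $v_*$, a graph $x_{10}=F(x_1,\dots,x_9)$ with the following property. For every nonzero $\mathbf h\in\R^7\times\{0\}\subset\R^9$, the Hessian matrix of $\partial_{\mathbf h}F$ at $v_*$ has rank at least $6$.
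\end{lemma}
\begin{proof}
Let $\mathbf n$ be the Hessian covariant of $v_*$. We use the coordinates $v=(1+t)v_*+D_Uv_*+z\mathbf n$ with $U\in\sll_3$, and write $\cC$ as $z=F(t,U)$. We will show that the rank condition holds for all $\mathbf h=(0,U)$ with $U\in\sll_3(\C)$ outside finitely many lines. A real hyperplane in $\sll_3(\R)$ containing none of these lines then serves as $\R^7$.

This claim is invariant under $G(\C)\times\C^\times$, so we take $v_*$ as in \S\ref{geom}. Then $v_*$ and $\mathbf n$ span the Hesse pencil, and we may scale $\mathbf n$ so that $\langle\xi_*,\mathbf n\rangle=1$. Also $\langle\xi_*,D_U\mathbf n\rangle=0$, because the $W_\chi$ fix $\xi_*$ and $\mathbf n$ but have no nonzero common fixed vector in $\sll_3$.

\emph{The cubic term.} Write $D_U^2v_*=\alpha v_*+D_{U'}v_*+Q_2(U)\mathbf n$. Applying $D_U$ and pairing with $\xi_*$ gives $Q_2(U,U')=Q_3(U)$, where $Q_2(U,U')=\langle\xi_*,D_UD_{U'}v_*\rangle$ is the symmetric bilinear form of $Q_2$. The point $\exp(U)v_*$ of the cone, rescaled so that $t=0$, has $\sll_3$-coordinate $U+\frac12U'+O(|U|^3)$ and $z=\frac12Q_2(U)+\frac16Q_3(U)+O(|U|^4)$. By homogeneity it follows that, to third order,
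\begin{equation}\label{taylor}
F(t,U)=\tfrac12Q_2(U)-\tfrac12tQ_2(U)-\tfrac13Q_3(U)+\cdots.
\end{equation}
We have $Q_3(U)=18\Theta(U^2,U,1)+6\Theta(U,U,U)$. Three nonzero elements of $\F_3^2$ with sum zero are either equal or form an affine line $\ell$ missing $0$. In the second case, the three points and the direction $\delta_\ell$ of $\ell$ represent the four elements of $\mathbb P^1(\F_3)$. The four corresponding values of $\kappa$ have sum $0$ and product $-1$. So \eqref{Theta} gives
\[
Q_3(U)=81\Big(\sum_\chi\kappa(\chi)u_\chi^3+3\sum_\ell\kappa(\delta_\ell)\prod_{\chi\in\ell}u_\chi\Big).
\]
Substitute $u_\chi=\kappa(\chi)y_\chi$, and put $Y=\sum y_\chi W_\chi\in\sll_3$. Then
\[
Q_3=81\Big(\sum_\chi y_\chi^3-3\sum_\ell\prod_{\chi\in\ell}y_\chi\Big)=27\tr Y^3,\qquad Q_2=27\sum_\chi\overline{\kappa(\chi)}\,y_\chi y_{-\chi}=:Q(Y).
\]
By \eqref{taylor}, the Hessian in question is a nonzero multiple of the quadratic form
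\begin{equation}\label{hess}
(t,Z)\longmapsto27\tr(YZ^2)+t\,Q(Y,Z),\qquad Z\in\sll_3.
\end{equation}

\emph{The rank of $\tr(YZ^2)$.} For diagonal $Y\ne0$ this form is $\sum Y_{ii}Z_{ii}^2+\sum_{i<j}(Y_{ii}+Y_{jj})Z_{ij}Z_{ji}$, which has rank at least $6$. By semicontinuity, the same bound holds whenever $Y$ is not nilpotent. For $Y=E_{01}+E_{12}$ the form is $Z_{20}(Z_{01}+Z_{12})-Z_{10}Z_{22}-Z_{21}Z_{00}$, of rank $6$. For $Y=E_{01}$ it is $Z_{20}Z_{12}-Z_{10}Z_{22}$. This has rank $4$, and its radical is the tangent space at $Y$ to the traceless matrices of rank one.

Hence \eqref{hess} has rank at least $6$ unless $Y$ has rank one and $Q(Y,\cdot)$ vanishes on that tangent space. This says that $Y$ is a singular point of the divisor $Q=0$ in the flag variety $\{Y=pl^t:l^tp=0\}\subset\mathbb P(\sll_3)$.

\emph{The singular points.} Exchanging $m$ and $m'$ conjugates $\kappa$, so by \eqref{Q2},
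\[
\tfrac16Q(pl^t)=\langle v_*,(Y\otimes Y\otimes1)\xi_*\rangle=\sum_{i\in\F_3}(p_i^2+2mp_{i+1}p_{i+2})(l_i^2+2m'l_{i+1}l_{i+2}).
\]
On the smooth surface $p_0=0$ we have $l=(a,bp_2,-bp_1)$, and this expression becomes
\[
2mp_1p_2\,a^2+2m'(p_2^3-p_1^3)\,ab+4p_1^2p_2^2\,b^2.
\]
Its discriminant in $(a,b)$ is $4m'^2(p_2^3-p_1^3)^2-32mp_1^3p_2^3$, which is squarefree because $m'^2+2m=3m+\frac32\ne0$. So the divisor meets $p_0=0$ in a smooth curve, and has no singular point there. The same holds for $l_0=0$ by symmetry. The singular locus therefore misses the hyperplane $Y_{00}=p_0l_0=0$, so it is finite.
\end{proof}

\subsection{Proof of the equidistribution theorem}
Put $L=qgV_\Z$. We may assume $q\|g\|\le\lambda^\epsilon$, since otherwise the theorem is trivial. Nonzero vectors of $L^*$ then have length $\gg\lambda^{-O(\epsilon)}$. If $n=2$, it follows that $\Pi(L)-1+\cR(L)\ll\lambda^{-1+O(\epsilon)}$, and \eqref{poisson} gives the theorem. If $n=3$ and $T\le\lambda^{1/2}$, no vector of $L^*$ is resonant, and \eqref{poisson} again suffices.

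In the remaining case, a partition of unity lets us assume that $\psi$ is supported near one point of $\cC$. The conclusion of Lemma \ref{rank6} is stable under small changes of the point and of the basis. For some $\ell=\lambda^{O(\epsilon)}$ we can choose $b_1,\dots,b_{10}\in L$ such that the $b_i/\ell$ are close to the basis given by the lemma. Split the sum into $\lambda^{O(\epsilon)}$ cosets of $\bigoplus\Z b_i$, and put $N=\lambda/\ell$. In the basis $b_i$, the sum over a coset is
\[
\sum_{(x,x_{10})}a\big(x/N,\ T(x_{10}-F(x))/N\big).
\]
Here $(x,x_{10})$ runs over a translate of $\Z^9\times\Z$, the function $F$ is homogeneous of degree one, and $a$ lies in a bounded subset of $C_c^\infty$.

Apply Poisson summation in $x_{10}$. The zero frequency gives the main term, with negligible error. The frequencies $|j|>\lambda^\epsilon T/N$ are also negligible. The rest contribute at most
\[
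\frac NT\sum_{0<|j|\le N^{1+O(\epsilon)}}|S_j|,\qquad S_j=\sum_xa_j(x/N)\,e(jF(x)),
\]
where the $a_j$ are bounded in $C_c^\infty$. Van der Corput differencing in the first seven variables gives, for $H=N^{3/10}$,
\[
|S_j|^2\ll\frac{N^9}{H^7}\sum_{\mathbf h\in\Z^7,\ |\mathbf h|\ll H}\Big|\sum_xa_j\Big(\frac{x+\mathbf h}N\Big)\overline{a_j\Big(\frac xN\Big)}\,e\big(jF(x+\mathbf h)-jF(x)\big)\Big|.
\]
For $\mathbf h\ne0$ the phase is $\pm\tau\varphi(x/N)$, where $\tau=|j||\mathbf h|\in[1,N^2]$ and $\varphi=\partial_{\mathbf h/|\mathbf h|}F+O(H/N)$ in $C^\infty$. By Lemma \ref{rank6} and compactness, some principal minor of the Hessian of $\varphi$, of size $s\ge6$, is bounded away from zero on the support.

Apply Poisson summation in these $s$ variables. There are $O((1+\tau/N)^s)$ significant frequencies, and by stationary phase each contributes $O(N^s\tau^{-s/2})$. The inner sum is therefore $\ll N^9(\tau^{-1/2}+\tau^{1/2}/N)^6$. Summing over $\mathbf h$ gives
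\[
S_j\ll N^9\big(H^{-7/2}+(|j|H)^{-3/2}+(|j|H/N^2)^{3/2}\big).
\]
Hence $\sum_j|S_j|\ll N^{9-1/20+O(\epsilon)}$, which proves Theorem \ref{equi}.\qed

\subsection{Congruence conditions}
\begin{cor}\label{count}
Let $w$ be a periodic function on $V_\Z$ with mean $\overline w$, and let $1\le T\le\lambda^k$.
\begin{itemize}
\item[\rm(a)] As $\lambda\to\infty$, we have
\[
\int_\cF\sum_vw(v)\Phi(gv)\,dg=\Vol(\cF)\,\overline w\int\Phi+o(\lambda^d/T),
\]
whether $v$ runs over the nontrivial forms or over the generic forms.
\item[\rm(b)] The part of this integral with $\|g\|>K$ is $\ll(1/K+o(1))\lambda^d/T$.
\item[\rm(c)] For $0<\delta\le1$, there are $O(\delta X^2+X^{5/3})$ nontrivial classes with $|A|\le\delta X$ and $B\ll X$.
\end{itemize}
\end{cor}
\begin{proof}
For (a) and (b), take $\eta$ small. Use Proposition \ref{cusp} where $\|g\|>\lambda^\eta$, and Theorem \ref{equi} elsewhere. The nongeneric forms are a thin set in the sense of Serre, because the universal form has no rational root or flex and its Jacobian has no rational $n$-torsion. By \cite[\S3.6]{Se} they lie in periodic sets of arbitrarily small density, so Theorem \ref{equi} lets us discard them.

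For (c), consider a dyadic range $|A|\asymp Y$, with $Y$ at least a large multiple of $X^{2/3}$. Part (a), with $\lambda^{2k}=Y$ and $T=Y^{3/2}/X$, gives $O(XY)$ classes. The remaining classes have naive height $O(X^2)$, so there are $O(X^{5/3})$ of them by \cite{BS2,BS3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubics}]
Use the parameters \eqref{crit}. Given a nonnegative $\omega_1\in C_c^\infty(\R\setminus\{0\})$, we can choose $\psi$ so that for large $X$,
\begin{equation}\label{orbint}
\int_{G(\R)}\Phi(gv)\,dg=\omega_1(A(v)/X)\,\omega(B(v)/X).
\end{equation}
By the volume computation in \cite[\S2.3]{BS3}, $\Vol(\cF)\int\Phi$ is $\frac49\zeta(2)\zeta(3)$ times the integral of \eqref{orbint} against $dI\,dJ$. Now apply \eqref{unfold} and Corollary \ref{count}(a),(c), approximating the square $|I|,|J|<X$ by such weights.
\end{proof}

\section{Uniformity estimates}\label{s4}
In this section $X=\lambda^{2k}$, and $0<\eta<1$ is fixed. Call a $\Gamma$-invariant set of forms, possibly depending on $X$, \emph{negligible} if for every $c$ it contains $o(X^2)$ nontrivial classes with $X/c\le|A|\le cX$ and $|B|\le cX$. By Corollary \ref{count}(b), a set is negligible if it has $o(X^2)$ elements in
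\[
\cS=\{v\in V_\Z\cap\lambda\Omega:|B(v)|\le cX\}
\]
for every $c$ and every compact $\Omega\subset\cU$. The nongeneric forms are negligible by Corollary \ref{count}(a).

\subsection{A geometric sieve in short boxes}
Let $Z\subset V$ be an irreducible variety over $\Q$ of codimension $2$, and let $\fa$ be the prime ideal of integer polynomials vanishing on $Z$. Call $v\in V_\Z$ \emph{$Z$-bad} if some prime $p>\lambda^\eta$ divides $P(v)$ for all $P\in\fa$.

\begin{lemma}\label{aux}
There is a constant $\vartheta=\vartheta(Z,\eta)>0$ with the following property for large $\lambda$. Let $v_0\in\Z^d$ and $\gamma\in\mathrm{GL}_d(\Z)$ have entries of absolute value at most $\lambda^2$. Then the $Z$-bad points $v=v_0+\gamma x$ with $|x|\le\lambda^\vartheta$ lie on $O_\eta(1)$ varieties over $\Q$ of degree $O_\eta(1)$. Each of these either has codimension at least $2$, or is a geometrically irreducible hypersurface containing $Z$.
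\end{lemma}
\begin{proof}
Let $\cP_j$ be the lattice of integer polynomials of degree at most $j$, with the Euclidean norm on their coefficients as polynomials in $x$. The sublattice $\fa_j=\fa\cap\cP_j$ is primitive, so it has the same covolume as its annihilator in the dual lattice. The annihilator has rank $O(j^{d-2})$ and has a basis independent of $v_0$ and $\gamma$. Each functional in this basis takes values $\ll_j\lambda^{O(j)}$ on the monomials in $x$. Hence
\begin{equation}\label{covol}
1\le\covol(\fa_j)\ll_j\lambda^{O(j^{d-1})}.
\end{equation}
All successive minima of $\fa_j$ are at least $1$. By Minkowski's second theorem, only $O(j^{d-1}/\eta)$ of them exceed $\lambda^{\eta/2}$. Since $\fa_j$ has rank $\asymp j^d$, for some $j=O_\eta(1)$ there is a nonzero $P\in\fa_j$ of norm at most $\lambda^{\eta/2}$. If $\vartheta$ is small, the value of $P$ at a bad point is divisible by $p$ and smaller than $p$ in absolute value. So $P$ vanishes at all bad points.

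Let $P_1\in\Z[x]$ be an irreducible factor of $P$, of degree $f\geq1$. Its norm is $O_\eta(\lambda^{\eta/2})$. If $P_1$ is not geometrically irreducible, its rational zeros lie in its singular locus, which has codimension at least $2$. So it remains to treat the case $P_1\notin\fa$.

Put $\mathfrak b_j=\fa_j+P_1\cP_{j-f}$. Multiplication by $P_1$ embeds $\cP_{j-f}/\fa_{j-f}$ in $\cP_j/\fa_j$, with operator norm $\ll_j\lambda$ for the quotient norms. The source has rank $O(j^{d-2})$ and covolume $1/\covol(\fa_{j-f})$. Therefore
\[
\covol(\mathfrak b_j)\ll_j\lambda^{O(j^{d-2})}\,\frac{\covol(\fa_j)}{\covol(\fa_{j-f})}.
\]
Let $j_0$ be large. Multiplying the last ratios along a progression of step $f$ and using \eqref{covol}, we find $j\in[j_0,2j_0]$ with $\covol(\mathfrak b_j)\ll_{j_0}\lambda^{O(fj_0^{d-2})}$. So the elements of $\mathfrak b_j$ of norm at most $\lambda^{\eta/2}$ span a subspace of $\cP_j\otimes\Q$ of codimension $O(fj_0^{d-2}/\eta)$. The multiples of $P_1$ have codimension $\gg j_0^{d-1}$. Thus, for a suitable $j_0=O_\eta(1)$, one of these small elements $P_2$ is coprime to $P_1$. As before, $P_2$ vanishes at all bad points on $P_1=0$ if $\vartheta$ is small.
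\end{proof}

\subsection{The geometric sieve near the cone}
Let $Z_1=\{A=B=0\}$. Let $Z_2$ consist of the squares of quadratic forms if $n=2$, and of the forms with a linear factor if $n=3$, in both cases over the algebraic closure. These varieties are irreducible of codimension $2$.

\begin{proposition}\label{sieve}
For $Z=Z_1$ and $Z=Z_2$, the $Z$-bad forms are negligible.
\end{proposition}

We use two results on integer points of size at most $R$. In both, the constants depend only on $\epsilon$, the degree and the ambient dimension.
\begin{itemize}
\item (Pila \cite{Pi}.) A geometrically irreducible affine variety of dimension $j$ and degree $f$ has $O(R^{j-1+1/f+\epsilon})$ such points.
\item (Salberger \cite[Theorem 7.2]{Sa}.) On a geometrically irreducible surface of degree $f$ in $\mathbb A^3_\Q$, all but $O(R^{2/\sqrt f+\epsilon})$ such points lie on $O(R^{1/\sqrt f+\epsilon})$ curves of bounded degree.
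\end{itemize}

\begin{proof}[Proof of Proposition \ref{sieve} for $n=2$]
Let $R=\lambda^{\vartheta/2}$. The set $\cS$ lies within $O(1)$ of $\cC$, so it is covered by $O((\lambda/R)^4)$ cubes of side $R$. No hyperplane contains $Z$. By Lemma \ref{aux} and Pila's bound, each cube has $O(R^{7/2+\epsilon})$ bad points. The total is $o(\lambda^4)$.
\end{proof}

For the rest of this subsection $n=3$.

\begin{lemma}\label{deg6}
An irreducible hypersurface containing $Z_1$ or $Z_2$ either is $A=0$ or has degree at least $6$.
\end{lemma}
\begin{proof}
The complete intersection $A=B=0$ is irreducible and is smooth at $y^2z-x^3$, so it is reduced. Hence the ideal of $Z_1$ is generated by $A$ and $B$, of degrees $4$ and $6$.

For $Z_2$, consider the space of cubics $\alpha x(y^2-z^2)+\beta y(z^2-x^2)+\gamma z(x^2-y^2)$. These are the cubics through the four points $(1:\pm1:\pm1)$ and the three diagonal points of that quadrangle. Every smooth cubic is equivalent to one of them: a general coset of its $2$-torsion is a quadrangle whose diagonal points lie on the curve. The six planes $\alpha=\pm\beta$, $\beta=\pm\gamma$, $\gamma=\pm\alpha$ lie in $Z_2$. So a polynomial of degree at most $5$ that vanishes on $Z_2$ vanishes on this space and on all its $\mathrm{GL}_3$-translates, and is zero.
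\end{proof}

Let $\Sigma$ be a compact neighbourhood, among the unit vectors of $\cC$, of the directions of $\Omega\cap\cC$. For $u\in\Sigma$ let $\mathbf n$ be a unit normal at $u$, and write $v=v_0u+v'+v_9\mathbf n$ with $v'\perp u,\mathbf n$. Define
\[
\tau_{u,\theta}(v)=\theta v_0u+v'+\theta^{-1}v_9\mathbf n,\qquad\Lambda(u,\theta)=\tau_{u,\theta}V_\Z.
\]
This lattice has covolume $1$. If $|u-u'|\ll\theta$, then $\langle u',\mathbf n\rangle\ll\theta^2$, and so $\tau_{u,\theta}\tau_{u',\theta}^{-1}$ is bounded.

Near $u$ the cone is $v_9/v_0=Q(v'/v_0)+O(|v'/v_0|^3)$ for a nondegenerate quadratic form $Q$. The form $Q_0=v_0v_9-Q(v')$ is preserved by $\tau_{u,\theta}$. Points of $\cS$ lie within $O(1/\lambda)$ of $\cC$. Hence, if $\theta=R/\lambda$ with $1\le R\le\lambda^{1/3}$, every $v\in\cS$ within angle $\theta$ of $u$ satisfies
\begin{equation}\label{cap}
|\tau_{u,\theta}v|\ll R,\qquad Q_0(\tau_{u,\theta}v)\ll1.
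\end{equation}

\begin{lemma}\label{dual}
For small $\theta,\varrho>0$,
\[
\int_\Sigma\#\{\zeta\in\Lambda(u,\theta)^*:0<|\zeta|\le\varrho\}\,du\ll\varrho^8\log(1/\theta).
\]
\end{lemma}
\begin{proof}
Such a $\zeta$ comes from a nonzero $\xi\in V_\Z^*$ with $|\xi_0|\le\varrho\theta$, $|\xi'|\le\varrho$ and $|\xi_9|\le\varrho/\theta$. Suppose that $|\xi|\asymp\mu$, so $1\ll\mu\ll\varrho/\theta$. By Lemma \ref{cone}(b), $\mathbf n$ lies on $\cC$ and $u$ is normal there. So the direction of $\xi$ lies in a compact subset of $\cU$, and
\[
B(\xi)\ll\mu^5\varrho\theta+\mu^4\varrho^2\ll\mu^4.
\]
By Theorem \ref{equi} there are $O(\mu^8)$ such $\xi$. For each of them, $\mathbf n$ is within $O(\varrho/\mu)$ of $\pm\xi/|\xi|$. Since the Gauss map of $\Sigma$ is an immersion, this confines $u$ to a set of measure $O((\varrho/\mu)^8)$. Now sum over dyadic $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sieve} for $n=3$]
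We may assume $\vartheta\le1/2$. Put $R=\lambda^{\vartheta/2}$ and $\theta=R/\lambda$, and let $\delta>0$ be a small absolute constant. Call $u\in\Sigma$ \emph{skew} if $\Lambda(u,\theta)^*$ has a nonzero vector of length at most $R^{-\delta}$.

\emph{Points near a skew direction.} Suppose that $v\in\cS$ is within angle $\theta$ of a skew direction. Then every $u\in\Sigma$ within angle $\theta$ of $v$ lies in the set $\mathcal E$ where $\Lambda(u,\theta)^*$ has a nonzero vector of length $O(R^{-\delta})$. Put $R_1=R^\delta$ and $\theta_1=R_1/\lambda$. By Lemma \ref{dual}, $\mathcal E$ has measure $O(R_1^{-8}\log\lambda)$. By \eqref{cap} at the scale $\theta_1$, the number of such $v$ is
\begin{align*}
&\ll\theta_1^{-8}\int_{\mathcal E}\#\{x\in\Lambda(u,\theta_1):|x|\ll R_1\}\,du\\
&\ll\theta_1^{-8}R_1^{10}\int_{\mathcal E}\#\{\zeta\in\Lambda(u,\theta_1)^*:|\zeta|\le R_1^{-1}\}\,du\ \ll\ \lambda^8R_1^{-6}\log\lambda.
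\end{align*}
The second step is Poisson summation for a majorant with compactly supported Fourier transform. The third uses the measure of $\mathcal E$ for $\zeta=0$, and Lemma \ref{dual} for $\zeta\ne0$.

\emph{The other points.} These are covered by $O(\theta^{-8})$ caps of radius $\theta$ about directions $u$ that are not skew. It suffices to show that each such cap contains $O(R^{7.95})$ bad points of $\cS$.

By transference, $\Lambda=\Lambda(u,\theta)$ has a reduced basis with lengths $O(R^\delta)$. In this basis the points \eqref{cap} have coordinates $O(R^{1+9\delta})$, so Lemma \ref{aux} applies. Since $A\ne0$ on $\cS$, Lemma \ref{deg6} reduces us to counting the points
\[
x\in\Lambda\cap\mathcal W,\qquad|x|\ll R,\qquad Q_0(x)\ll1,
\]
where $\mathcal W$ has bounded degree, and either has codimension at least $2$ or is a geometrically irreducible hypersurface of degree $f\ge6$.

The form $Q_0$ is definite on some $3$-dimensional subspace. Choose $h_1,h_2,h_3\in\Lambda$ that, after division by a large multiple of $R^\delta$, are close to an orthonormal basis of this subspace. Partition $\Lambda$ into the cosets $\{x+\sum y_ih_i:y\in\Z^3\}$. Call a coset \emph{regular} if $\mathcal W$ cuts its affine span in a set of dimension at most $1$, or in a geometrically irreducible surface of degree $f$.

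By the theorems of Bertini and Noether, the tuples $(x,h_1,h_2,h_3)$ giving an irregular coset are zeros of a nonzero polynomial of bounded degree. After changing the $h_i$ by bounded combinations of the reduced basis, we may assume that this polynomial is not identically zero in $x$. Each coset that meets our ball has $\gg R^{3-3\delta}$ points in a ball of twice the radius. Hence $O(R^{7+O(\delta)})$ cosets meet the ball, and $O(R^{6+O(\delta)})$ of them are irregular.

In a coset, the condition $Q_0\ll1$ confines $y$ to a shell $|Q_1(y-y_0)-t|\ll1$, where $Q_1(y)\asymp|y|^2$ and $t\ll R^2$. A line contains $O(1)$ integer points of the shell. Any other irreducible curve of bounded degree contains $O(R^{1/2+\epsilon})$, by Pila's bound. By Salberger's theorem, a regular coset therefore contributes
\[
\ll R^{1/\sqrt6+1/2+2\epsilon}+R^{2/\sqrt6+\epsilon}\ll R^{0.91}.
\]
For an irregular coset we count the whole shell. Each slice $y_3=\text{const}$ is bounded, or is an elliptical annulus of radius $s\ll R$ and width $O(1/s)$. Three integer points in an arc of length a small multiple of $s^{1/3}$ span a triangle of area less than $1/2$, so they are collinear. Thus each slice has $O(R^{2/3})$ integer points, and the shell has $O(R^{5/3})$.

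In total the cap contains $O(R^{7.91+O(\delta)})$ bad points, which suffices for small $\delta$.
\end{proof}

\subsection{Forms with a single node}
For $p\geq5$, call $v$ \emph{nodal at $p$} if $p^2\mid\Delta(v)$ and $v\bmod p$ lies on neither $Z_1$ nor $Z_2$.

\begin{proposition}\label{nodal}
The forms that are nodal at some prime $p>\lambda^\eta$ are negligible.
\end{proposition}

For quartic forms we need a lemma on cubic orders.

\begin{lemma}\label{order}
Let $\mathcal O$ be an order of discriminant $D$ in a cubic field. There are $O(1+(X/|D|)^{1/2})$ primitive $\alpha\in\mathcal O/\Z$ whose trace-free part has characteristic polynomial $x^3+ax+b$ with $|a|\asymp X$ and $b\ll X$.
\end{lemma}
\begin{proof}
The trace-free parts form a plane lattice of covolume $\asymp|D|^{1/2}$. The polynomial has one real root of size $O(1)$, and its other roots are $O(X^{1/2})$. So $\alpha$ lies in one of at most three symmetric convex sets of area $O(X^{1/2})$. Such a set contains $O(1+\text{area}/\text{covolume})$ primitive vectors.
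\end{proof}

Suppose that a collection of such orders, counted with multiplicity, has $O(Y)$ members with $|D|\le Y$ for every $Y$. Then the number of pairs $(\mathcal O,\alpha)$ as in the lemma with $D\ll X^3/p_0^2$ is
\begin{equation}\label{orders}
\ll X^3/p_0^2+X^2/p_0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{nodal}]
\emph{Cubic forms.} We use a transformation from \cite{BS3,Bh2}. The reduction of $v$ is an irreducible nodal cubic, and we move the node to $(0:0:1)$. The differential of $\Delta$ at the reduction is a nonzero multiple of the $z^3$-coefficient. So $p^2$ divides this coefficient of $v$, and $v'=p^{-2}v(px,py,z)$ is integral. It is $G(\Q)$-equivalent to $v$, and divisible by $z$ modulo $p$. The class of $v$ is determined by the class of $v'$, the prime $p$, and one of at most three linear factors of $v'\bmod p$. Only $O(1/\eta)$ primes $p>\lambda^\eta$ divide $\Delta$, so Proposition \ref{sieve} for $Z_2$ gives the result.

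\emph{Quartic forms, $p\le p_0:=\lambda^{21/20}$.} The reduction of $v$ has one double root and two simple roots. As above, $v$ is equivalent to a form
\begin{equation}\label{shape}
a_0x^4+a_1x^3y+a_2x^2y^2+pa_3xy^3+p^2a_4y^4,\qquad a_i\in\Z.
\end{equation}
In other words, $v$ lies in $L=\mathfrak m^2\cdot\mathrm{Sym}^2\Z^2$ for one of the $p+1$ lattices $\mathfrak m$ of linear forms of index $p$. The lattice $L$ has index $p^3$ in $V_\Z$.

Apply \eqref{poisson} to $L$, with $\Phi$ majorizing $\cS$ and with $T=\lambda^{1-2\epsilon}p^{-2/3}$. In the coordinates \eqref{shape}, the coefficients of $\zeta\in L^*$ have denominators dividing $1,1,1,p,p^2$. So $J(\zeta)\in p^{-2}\Z$ by \eqref{J}. By \eqref{res}, a resonant $\zeta$ would have $|\zeta|\gg p^{-2/3}$, contradicting $|\zeta|\le T\lambda^{\epsilon-1}$. Hence
\[
\#(\cS\cap L)\ll\lambda^{4+2\epsilon}p^{-7/3}\,\Pi(L).
\]
Let $m_1,m_2$ be a reduced basis of $\mathfrak m$, with $|m_1|\le|m_2|\asymp p/|m_1|$. Choose $l\in\{x,y\}$ not proportional to $m_1$. Applying \eqref{Pi} to the vectors $m_1^2x^2$, $m_1^2xy$, $m_1^2y^2$, $m_1m_2l^2$, $m_2^2l^2$ gives
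\[
\Pi(L)\ll\Big(1+\frac p\lambda\Big)^4\Big(1+\frac{p^2}{\lambda|m_1|^2}\Big).
\]
Since $m_1$ determines $\mathfrak m$, the sum of this over $\mathfrak m$ is $\ll p(1+p/\lambda)^5\log p$. Summing over $\lambda^\eta<p\le p_0$, we obtain
\[
\ll\lambda^{4+3\epsilon}\big(\lambda^{-\eta/3}+p_0^{14/3}\lambda^{-5}\big)=o(\lambda^4)
\]
elements of $\cS$.

\emph{Quartic forms, $p>p_0$.} We may assume that $v$ is generic. To \eqref{shape} attach the ternary quadratic forms
\[
q_1=pz_1^2-z_0z_2,\qquad q_2=a_0z_0^2+a_1z_0z_1+a_2z_1^2+a_3z_1z_2+a_4z_2^2.
\]
They have no common rational zero. Their resolvent $4\det(sq_1+tq_2)$ is $\pm p^{-2}g(ps,t)$, where $g$ is the monic cubic resolvent of $v$. It is therefore irreducible, of discriminant $D\ll X^3/p_0^2$. Bhargava \cite[Theorem 7]{Bh1} proved that integral pairs with no common rational zero, irreducible resolvent and $|D|\le Y$ form $O(Y)$ orbits under $\mathrm{GL}_2(\Z)\times\mathrm{SL}_3(\Z)$.

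The pencil $\Z q_1+\Z q_2$ is identified with $\mathcal O/\Z$, where $\mathcal O$ is the cubic order whose index form is the resolvent. The form $q_1$ corresponds, up to sign, to a root $\alpha$ of $g$. The trace-free part of $\alpha$ has characteristic polynomial $x^3-\frac13I(v)x\pm\frac1{27}J(v)$. By \eqref{orders}, there are $O(\lambda^{3.9})$ possibilities for the pencil together with its member $q_1$.

These data determine the class of $v$ up to $O(1)$ choices. Indeed $p=|4\det q_1|$, and $q_1\bmod p$ has two linear factors, each defining a sublattice of index $p$. On one of them, $q_1/p$ defines a conic isomorphic to $\mathbb P^1_\Z$, and the restriction of $q_2$ to that conic is $v$. The total is again $o(\lambda^4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
By Corollary \ref{count}(c) we may assume $|A|\ge\delta X$, and let $\delta\to0$ at the end. Majorize the region by weights \eqref{orbint}, with $\int\Phi\ll X^2$ uniformly in $\delta$. Let $\eta$ be small. By Propositions \ref{sieve} and \ref{nodal}, the primes $p>\lambda^\eta$ contribute $o(X^2)$. By Proposition \ref{cusp}, so does the range $\|g\|>\lambda^\eta$ in \eqref{unfold}. For $M<p\le\lambda^\eta$, the condition $p^2\mid\Delta$ has density $O(p^{-2})$. Theorem \ref{equi}, with $q=p^2$, bounds the contribution of these primes by $O(X^2/M)+O(X^2\lambda^{O(\eta)-1/25})$.
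\end{proof}

\section{The average size of Selmer groups of elliptic curves}\label{s5}
For each prime $p$, let $\Sigma_p\subset\Z_p^2\setminus(p^4\Z_p\times p^6\Z_p)$ have positive measure and boundary of measure zero. Let $\mathfrak F$ be the family of curves $E_{A,B}$ with $(A,B)\in\Sigma_p$ for all $p$. As in \cite{BS2}, the family is \emph{large} if, for all large $p$, the set $\Sigma_p$ contains every pair with $p^2\nmid\Delta$. For a rectangle $\mathcal D\subset\R^2$ with sides parallel to the axes, let $\mathfrak F(X\mathcal D)$ be the set of curves in $\mathfrak F$ with $(A,B)\in X\mathcal D$. Theorem \ref{main} is a special case of the following.

\begin{theorem}\label{large}
Let $\mathfrak F$ be a large family, $\mathcal D$ a bounded rectangle of positive area, and $n\in\{2,3\}$. As $X\to\infty$, the average of $\#\Sel_n(E)$ over $\mathfrak F(X\mathcal D)$ tends to $n+1$.
\end{theorem}

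\subsection{Counting elliptic curves in a large family}
The next statement appears for the height $h$ in \cite[\S5.1]{Ja}. Lemma \ref{order} gives a short proof.

\begin{lemma}\label{curves}
We have $\#\mathfrak F(X\mathcal D)\sim X^2\Vol(\mathcal D)\prod_p\Vol(\Sigma_p)$.
\end{lemma}
\begin{proof}
It suffices to show that $O(X^2/M)+o(X^2)$ pairs with $|A|\asymp X$ and $B\ll X$ have $p^2\mid\Delta$ for some $p>M$. If $p\mid A$, then $p\mid B$, and this is clear. Suppose that $p\nmid A$. Then $B$ lies in at most two classes modulo $p^2$, so the primes $p\le X^{2/3}$ contribute $O(X^2/M+X^{5/3})$.

For larger $p$, discard the $O(X^{1+\epsilon})$ pairs for which $x^3+Ax+B$ is reducible. For the other pairs, a translate of this polynomial has the form $x^3+ax^2+pbx+p^2c$. Its root is primitive modulo $\Z$ in the cubic order with index form $(p,a,b,c)$, which has discriminant $\Delta/p^2$. By Davenport \cite{Da} there are $O(Y)$ cubic orders with $|D|\le Y$. So \eqref{orders} bounds the number of these pairs by $O(X^{5/3})$.
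\end{proof}

\subsection{Proof of the main theorem}
Normalize Haar measures on $G$ by an invariant differential over $\Z$, so that $\Vol(\cF)\prod_p\Vol(G(\Z_p))=n$ is the Tamagawa number. A form is \emph{soluble} over a field if its genus one curve has a point there. We quote the following from \cite[\S3]{BS2} and \cite[\S3]{BS3}. There are a constant $\mathcal J\in\Q^\times$ and $G(\Z_p)$-invariant functions $\phi_p:V_{\Z_p}\to[0,1]$, locally constant outside closed sets of measure zero, with these properties. We put $\phi=\prod_p\phi_p$.
\begin{itemize}
\item[(i)] For large $p$, we have $\phi_p(v)=1$ whenever $p^2\nmid\Delta(v)$.
\item[(ii)] The sum of $\phi(v)/\#\Gamma_v$ over the nontrivial $\R$-soluble classes with invariants $(A,B)$ equals $(\#\Sel_n(E)-1)/\#E(\Q)[n]$ if $E=E_{A,B}$ is in $\mathfrak F$, and is zero otherwise.
\item[(iii)] We have $\int\phi_p=|\mathcal J/n|_p\Vol(G(\Z_p))\Vol(\Sigma_p)$.
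\item[(iv)] If $\int_{G(\R)}\Phi(gv)\,dg$ equals $\sigma(A(v),B(v))$ for $\R$-soluble $v$ and vanishes otherwise, then $\int\Phi=|\mathcal J/n|\int\sigma\,dA\,dB$.
\end{itemize}
In the notation of those papers, $\phi_p$ is $1/m_p$ on the $\Q_p$-soluble forms with invariants in $\Sigma_p$, and is zero elsewhere. The factors $|1/n|$ are the ratios $\#(E(K)/nE(K))/\#E(K)[n]$ for $K=\Q_p$ and $K=\R$.

\begin{proof}[Proof of Theorem \ref{large}]
Use the parameters \eqref{crit}. Choose $\psi$ so that (iv) applies with $\sigma=\omega_1(A/X)\omega(B/X)$, where $\omega_1\in C_c^\infty(\R\setminus\{0\})$ is nonnegative. Apply \eqref{unfold} to the weight $\phi$ on the nontrivial forms.

By (i) and Theorem \ref{tail}, replacing $\phi$ by $\prod_{p\le M}\phi_p$ changes the result by $O(X^2/M)+o(X^2)$. This finite product lies between periodic functions with arbitrarily close means, so Corollary \ref{count}(a) applies to it. The stabilizer of a form in $G(\Q)$ is $E(\Q)[n]$, so the curves with $E(\Q)[n]\ne0$ correspond to nongeneric forms and contribute $o(X^2)$. Letting $M\to\infty$ and using (ii)--(iv) and the product formula, we obtain
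\begin{align*}
\sum_{E_{A,B}\in\mathfrak F}\big(\#\Sel_n(E_{A,B})-1\big)\,\sigma(A,B)&=\Vol(\cF)\int\Phi\cdot\prod_p\int\phi_p+o(X^2)\\
&=n\int\sigma\,dA\,dB\cdot\prod_p\Vol(\Sigma_p)+o(X^2).
\end{align*}
Approximate the characteristic function of $X\mathcal D$ by such $\sigma$, using Corollary \ref{count}(c) near $A=0$. Comparison with Lemma \ref{curves} shows that $\#\Sel_n-1$ has average $n$.
\end{proof}

\subsection{Ranks}
\begin{proof}[Proof of Corollary \ref{rank}]
As in \cite{BS3,BS5}, we compare $E=E_{A,B}$ with its twist $E'=E_{A,-B}$ by $-1$, which has the same height. Let $W$ denote the root number, and let $\chi$ be the nontrivial character modulo $4$. At an odd prime $p$, the twist multiplies the local root number by $\chi(p)^{f_p}$, where $f_p$ is the conductor exponent. Moreover
\[
\prod_{p\ \mathrm{odd}}\chi(p)^{v_p(\Delta)}=\operatorname{sgn}(\Delta)\,\chi\big(\Delta/2^{v_2(\Delta)}\big).
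\]
Hence
\[
W(E)W(E')=\operatorname{sgn}(\Delta)\prod_p\varepsilon_p(A,B),
\]
where each $\varepsilon_p$ is a locally constant sign on $\Z_p^2\setminus\{\Delta=0\}$. For odd $p$ it equals $\chi(p)^{v_p(\Delta)-f_p}$, which is $1$ if $p\ge5$ and $p^2\nmid\Delta$.

Let $\mathfrak F^\pm$ be the set of curves with $W(E)W(E')=\pm1$. The curves with $p^2\nmid\Delta$ for all $p>M$ split into finitely many large families on which all the $\varepsilon_p$ are constant. By Lemma \ref{curves} and Theorem \ref{large}, the remaining curves have density $O(1/M)$, even when weighted by $\#\Sel_3$. Also $\operatorname{sgn}\Delta=-\operatorname{sgn}A$ unless $A\ll X^{2/3}$, a range that we may ignore by Corollary \ref{count}(c). Apply Lemma \ref{curves} and Theorem \ref{large} to the halves $A>0$ and $A<0$ of each of these families, and let $M\to\infty$. This shows that each of $\mathfrak F^\pm$ has density $1/2$, and that $\#\Sel_3$ has average $4$ on each.

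Put $s=\dim_{\F_3}\Sel_3(E)$, an upper bound for the rank. By Dokchitser and Dokchitser \cite{DD}, $(-1)^s=W(E)$ whenever $E(\Q)[3]=0$, and this holds outside a set of density zero. The involution $E\mapsto E'$ preserves $\mathfrak F^-$ and reverses the root number there. So $(-1)^s$ has average $0$ on $\mathfrak F^-$. For all integers $s\ge0$,
\[
6s\le3^s+3,\qquad 4s\le3^s-(-1)^s,\qquad 8\cdot\mathbf 1_{s=0}\ge6+3(-1)^s-3^s.
\]
The first inequality bounds the average rank on $\mathfrak F^+$ by $7/6$, and the second bounds it on $\mathfrak F^-$ by $1$. Together they give $13/12$. The third shows that at least a quarter of $\mathfrak F^-$ has rank $0$.
\end{proof}

\end{document}
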